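# An infinite family in even trivalent graph homology, and the rational homotopy of Diff(S⁴)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let 𝒜_g be the space of connected trivalent graphs of loop order g, oriented by an ordering of their edges, modulo IHX. It is the top-degree cohomology of Kontsevich's even graph complex, and it was known to be nonzero for g = 3, 6, 10. We prove that 𝒜_{4k+2} ≠ 0 for every k ≥ 1. By a theorem of Watanabe, it follows that π_{4k}Diff(S⁴) ⊗ ℚ ≠ 0 for every k ≥ 1. The proof adapts the 𝔤𝔩(N) surface method that Dasbach used for Vassiliev invariants, with boundary components that anticommute.

## 1. Introduction

For g ≥ 2, consider the ℚ-vector space spanned by isomorphism classes of pairs (Γ, o). Here Γ is a connected trivalent graph without self-loops and with 2g − 2 vertices, and o is an ordering of its edges. Let 𝒜_g be the quotient by two relations.

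* **Sign.** Permuting the edges multiplies (Γ, o) by the sign of the permutation.
* **IHX.** Take an edge-ordered graph without self-loops that has one 4-valent vertex and is otherwise trivalent. Split that vertex in the three possible ways, placing the new edge first. The three resulting graphs sum to zero.

Thus 𝒜_g is the g-loop part of H^{g−3}(GC₂), the top-degree cohomology of the even graph complex. In Watanabe's notation it is 𝒜^{even}_{g−1}.

### Previous results

Computer calculations of Bar-Natan and McKay [BM], Brun and Willwacher [BW], and Willwacher [Wi] give:

| g | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 | 14 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| dim 𝒜_g | 0 | 1 | 0 | 0 | 1 | 0 | 0 | 0 | 1 | 0 | 0 | ≤ 1 | ≤ 1 |

Willwacher notes that no matching lower bounds are known for g = 13, 14, and conjectures that both upper bounds are attained [Wi, §2]. I know of no earlier proof that 𝒜_g ≠ 0 for any g > 10. In the odd graph complex, by contrast, simple Lie algebras detect trivalent classes in every loop order.

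Whether 𝒜_g is nonzero infinitely often matters in topology because of Watanabe's disproof of the 4-dimensional Smale conjecture.

**Theorem (Watanabe [Wa1], [Wa2, Theorem 1.1]).** For even d ≥ 4 and m ≥ 1, Kontsevich's characteristic classes give a surjection
$$\pi_{(d-3)m}\,B\mathrm{Diff}(D^d,\partial)\otimes\mathbb R\longrightarrow \mathcal A_{m+1}\otimes\mathbb R .$$

With the table above, this yields three nonzero rational homotopy groups of BDiff(D⁴, ∂), in degrees 2, 5 and 9.

### New results

Let N = 4k with k ≥ 1. For σ ∈ S_N, the *barrel graph* B_σ consists of two cycles p₀p₁…p_N and q₀q₁…q_N, joined by the spokes p₀q₀ and p_i q_{σ(i)} for 1 ≤ i ≤ N. Its loop order is N + 2. Order its edges as follows: first p₀p₁, …, p_N p₀, then q₀q₁, …, q_N q₀, then the spokes in the order of their endpoints q₀, …, q_N. Put
$$X_k=\sum_{\sigma\in S_N}B_\sigma .$$

**Theorem 1.** For every k ≥ 1 there is an explicit linear map w: 𝒜_{4k+2} → ℚ with
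$$w(X_k)=\pm\,8\,(4k+1)!\,.$$
In particular, 𝒜_{4k+2} ≠ 0.

**Corollary 2.** For every k ≥ 1,
$$\pi_{4k+1}B\mathrm{Diff}(D^4,\partial)\otimes\mathbb Q\neq0\qquad\text{and}\qquad \pi_{4k}\mathrm{Diff}(S^4)\otimes\mathbb Q\neq 0 .$$

To my knowledge, it was not previously known that Diff(S⁴) has nonzero rational homotopy in infinitely many degrees.

**Corollary 3.** dim 𝒜₁₄ = 1, as conjectured in [Wi].

**Corollary 4.** For every g ≥ 6 with g ≡ 2 (mod 4), the moduli space of curves has top-weight cohomology in its middle degree:
$$\mathrm{Gr}^W_{6g-6}H^{3g-3}(\mathcal M_g;\mathbb Q)\ne0 .$$

The proof of Theorem 1 is self-contained and uses no computer calculation.

### Method and credits

Dasbach [D], building on [BN] and [CD], bounds spaces of diagrams from below as follows. He thickens a diagram with legs into a surface in all possible ways, and records a boundary component carrying j legs by a variable c_j. He then extracts single monomials, belonging to one topological type of surface, and evaluates them on a suitable family of diagrams.

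We follow this plan with three changes.

1. The variables c_j anticommute. This produces the sign rule of 𝒜_g.
2. We create legs by deleting one vertex of the closed graph, and extract the coefficient of c₀c₁c₂.
3. The contributing surfaces have genus 2k − 1, so planarity arguments are unavailable. We compute the coefficient with 2 × 2 matrices.

The calculus of anticommuting cyclic words, and its realization by the odd trace of the queer superalgebra, are due to Barannikov [Ba1, Ba2]. We prove what we need of both. Keeping the empty boundary component c₀ is essential, since it vanishes in every queer superalgebra.

Deleting a vertex is modelled on Vogel's work on the odd complex [V]. Barrel graphs come from [Kn] and [Wi]. The sum X_k is suggested by the bracket of a loop class with a wheel class in the spectral sequence of [KWZ].

## 2. Anticommuting cyclic words

Fix an infinite alphabet. Let E be the exterior algebra over ℚ with one generator ⟨A⟩ for each word A up to rotation. The empty word is allowed, and its generator is denoted ν. Thus ν ≠ 0 and ν² = 0. We extend ⟨·⟩ linearly, and write [a,b] = ad_a(b) = ab − ba.

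For a finite set S of letters, let E(S) be the span of the monomials in which each letter of S occurs exactly once and no other letter occurs. For P ∈ E(S) and a ∈ S, let P(a→U) be the result of substituting U for a. In particular, P(a→1) erases a. All products below have factors with disjoint sets of letters.

For distinct a, b ∈ S, define Δ_{ab}: E(S) → E(S∖{a,b}) by moving the factors containing a and b to the front and setting
$$\Delta_{ab}\big(\langle aAbB\rangle R\big)=2\langle A\rangle\langle B\rangle R,\qquad \Delta_{ab}\big(\langle aA\rangle\langle bB\rangle R\big)=\langle AB\rangle R. \tag{1}$$
Here A and B are possibly empty words.

Directly from (1), Δ_{ba} = −Δ_{ab}, and Δ_{ab} changes the parity of the number of factors. Hence, if Q is a product of |Q| generators containing neither a nor b, then
$$\Delta_{ab}(PQ)=(\Delta_{ab}P)\,Q,\qquad \Delta_{ab}(QP)=(-1)^{|Q|}\,Q\,\Delta_{ab}P. \tag{2}$$
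Also, Δ_{ab} commutes with erasing any third letter.

**Lemma 5.** For distinct letters a, b, c, d, we have Δ_{cd}Δ_{ab} = −Δ_{ab}Δ_{cd}.

*Proof.* Consider a monomial P. If no factor meets both {a,b} and {c,d}, the claim follows from (2).

Otherwise, use (2) to discard the factors containing none of the four letters. Up to the exchanges a↔b, c↔d and (a,b)↔(c,d), five cases remain.

| P | Δ_{ab}P | Δ_{cd}P | Δ_{cd}Δ_{ab}P |
|---|---|---|---|
| ⟨aAbBcCdD⟩ | 2⟨A⟩⟨cCdDB⟩ | 2⟨C⟩⟨aAbBD⟩ | 4⟨A⟩⟨BD⟩⟨C⟩ |
| ⟨aAcBbCdD⟩ | 2⟨cBA⟩⟨dDC⟩ | 2⟨bCB⟩⟨aAD⟩ | 2⟨ADCB⟩ |
| ⟨aAbBcC⟩⟨dD⟩ | 2⟨A⟩⟨cCB⟩⟨dD⟩ | ⟨aAbBDC⟩ | −2⟨A⟩⟨BDC⟩ |
| ⟨aAcC⟩⟨bBdD⟩ | ⟨cCBdDA⟩ | ⟨aADbBC⟩ | −2⟨AD⟩⟨BC⟩ |
| ⟨aAcC⟩⟨bB⟩⟨dD⟩ | ⟨cCBA⟩⟨dD⟩ | −⟨aADC⟩⟨bB⟩ | ⟨ADCB⟩ |

In each row, applying Δ_{ab} to the third entry gives minus the fourth. ∎

To a trivalent vertex with half-edges a, b, c we attach
$$Y(a,b,c)=\langle abc\rangle-\langle acb\rangle=\langle a[b,c]\rangle=\langle [a,b]c\rangle .$$
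This element is odd, and is antisymmetric in its three letters. By (1), if P contains the letter t, then
$$\Delta_{st}\big(Y(s,a,b)\,P\big)=P(t\to[a,b]). \tag{3}$$
For P ∈ E(S) and s ∉ S, telescoping within each cyclic word gives
$$\sum_{r\in S}P(r\to[r,s])=0. \tag{4}$$

A *contracted product* is an element obtained from a product of Y's by applying operators Δ. Since Y(1,b,c) = 0 and erasing commutes with contraction,
$$T(a\to1)=0\quad\text{for every contracted product } T \text{ and every letter } a \text{ of } T. \tag{5}$$

Finally, define ε: E({a,b,c}) → ℚ as the sum of the coefficients of the three monomials
$$\nu\langle a\rangle\langle bc\rangle,\qquad \nu\langle b\rangle\langle ca\rangle,\qquad \nu\langle c\rangle\langle ab\rangle .$$
It is invariant under every renaming of the three letters.

Geometrically, each term of a contracted product is a thickening of a diagram, and its factors are the boundary components. So ε is the coefficient of c₀c₁c₂.

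## 3. The weight system

Let g ≥ 3, let Γ be a connected trivalent graph of loop order g without self-loops, and let v be a vertex. We use half-edges as letters.

First suppose that the ordering o = (e₁, …, e_n) begins with the three edges at v. Let l₁, l₂, l₃ be the half-edges of e₁, e₂, e₃ that are not at v. Make the following choices.

* List the vertices other than v, and order the half-edges (a_i, b_i, c_i) at the i-th one. This gives a list λ = (a₁, b₁, c₁, …, a_m, b_m, c_m).
* For j ≥ 4, order the two half-edges (s_j, t_j) of e_j. This gives a list μ = (l₁, l₂, l₃, s₄, t₄, …, s_n, t_n).

The two lists enumerate the same set. Let sgn(λ,μ) be the sign of the permutation relating them, and put
$$w_v(\Gamma,o)=\operatorname{sgn}(\lambda,\mu)\;\varepsilon\Big(\Delta_{s_4t_4}\cdots\Delta_{s_nt_n}\big(Y(a_1,b_1,c_1)\cdots Y(a_m,b_m,c_m)\big)\Big). \tag{6}$$

This does not depend on the choices. Exchanging two vertices, exchanging two half-edges at a vertex, or exchanging s_j with t_j changes the sign of both factors in (6).

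Exchanging two of e₁, e₂, e₃ changes the sign of the first factor only. By Lemma 5, exchanging two of e₄, …, e_n changes the sign of the second factor only. So (6) extends uniquely to all orderings o in a way that satisfies the sign relation.

**Lemma 6.** The number w_v(Γ,o) does not depend on v.

*Proof.* If Γ has two parallel edges, exchanging them is an automorphism that fixes every vertex and is odd on edges. Then every w_v vanishes.

So assume Γ is simple. By connectedness it suffices to compare adjacent vertices v and v′, joined by an edge e. Let T be the contracted product formed from all other vertices and all edges between them. Then T ∈ E({a,b,c,d}), where a, b are the half-edges leading to v and c, d are those leading to v′.

For distinct r, s ∈ {a,b,c,d} and new letters q, r′, s′, put
$$\varphi(r,s)=\varepsilon\big(\Delta_{r'r}\Delta_{s's}(Y(q,r',s')\,T)\big).$$
By Lemma 5 and the antisymmetry of Y, we have φ(r,s) = φ(s,r).

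Write e_r for the edge containing r. Compute w_v with the edge order (e, e_a, e_b, e_c, e_d, …), and w_{v′} with the order (e, e_c, e_d, e_a, e_b, …). These orders differ by an even permutation.

For w_v take λ = (q, c′, d′, …) and μ = (q, a, b, c′, c, d′, d, …). For w_{v′} take λ = (q, a′, b′, …) and μ = (q, c, d, a′, a, b′, b, …), with the same remaining entries. The signs sgn(λ,μ) agree, because (a,b,c,d) ↦ (c,d,a,b) is even. Thus, with a common sign,
$$w_v=\pm\varphi(c,d),\qquad w_{v'}=\pm\varphi(a,b).$$

We claim that
$$\varphi(a,b)+\varphi(a,c)+\varphi(a,d)=0. \tag{7}$$
By (3), and after renaming q as r, we have φ(a,r) = ε(Δ_{a′a}T(r→[r,a′])). By (4), the left side of (7) is therefore
$$-\varepsilon\big(\Delta_{a'a}\,T(a\to[a,a'])\big).$$
For a monomial ⟨aA⟩R, formula (1) gives
$$\Delta_{a'a}\big((\langle aa'A\rangle-\langle a'aA\rangle)R\big)=2\langle A\rangle\nu R-2\nu\langle A\rangle R=-4\nu\langle A\rangle R .$$
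Hence Δ_{a′a}T(a→[a,a′]) = −4ν·T(a→1), which is zero by (5). This proves (7).

The same identity holds with b, c or d in the role of a. Add the identities for a and b, and subtract those for c and d. The result is 2φ(a,b) − 2φ(c,d) = 0. ∎

Write w(Γ,o) for the common value.

**Proposition 7.** The function w satisfies IHX, and so defines a linear map 𝒜_g → ℚ.

*Proof.* Let a, b, c, d be the half-edges at the 4-valent vertex. Since g ≥ 3, the graph has another vertex v. By Lemma 6 we may evaluate all three splittings using w_v.

The splittings have a new edge (s,t) and new vertices (s,a,b) and (t,c,d), with a, b, c permuted cyclically. Move the new edge to the end of the order and the edges at v to the beginning. This multiplies all three terms by the same sign. The factor sgn(λ,μ) is also the same in all three, since a 3-cycle is even.

List the two new vertices first. The first contraction performed in (6) is then
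$$\Delta_{st}\big(Y(s,a,b)\,Y(t,c,d)\,R\big)=\big\langle[[a,b],c]\,d\big\rangle R .$$
The sum over cyclic permutations of a, b, c vanishes by the Jacobi identity. ∎

## 4. The barrel sum

From now on N = 4k. We compute w(B_σ) by deleting q₀.

For 1 ≤ i ≤ N, let b_i be the half-edge of the spoke at q_i, and let a_i be the other half of that spoke. So p_i carries a_{σ(i)}. Call the three legs x (at p₀), y (at q₁) and z (at q_N).

By repeated use of (3), contracting the edges of the path q₁…q_N gives, up to sign,
$$C=\big\langle y\cdot \mathrm{ad}_{b_1}\cdots\mathrm{ad}_{b_N}(z)\big\rangle .$$
Likewise, contracting the edges of a cycle with legs ℓ₀, …, ℓ_N gives, up to sign,
$$W(\ell_0,\dots,\ell_N)=\Delta_{st}\big\langle s\cdot\mathrm{ad}_{\ell_0}\cdots\mathrm{ad}_{\ell_N}(t)\big\rangle=2\sum_{I\sqcup J=\{0,\dots,N\}}(-1)^{|J|}\langle \ell_I\rangle\langle\bar\ell_J\rangle. \tag{8}$$
Here $\ell_I$ is the product over I in increasing order, and $\bar\ell_J$ is the product over J in decreasing order. Both unspecified signs depend only on N.

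In (6), list the vertices as p₀, …, p_N, q₁, …, q_N, and order the half-edges at each as (previous, spoke, next). Then λ depends on σ only through the permutation of the letters a_i. The list μ and the required reordering of the edges can be chosen independently of σ. Therefore
$$w(X_k)=\pm\,\varepsilon\Big(\Delta_{a_1b_1}\cdots\Delta_{a_Nb_N}\Big(\sum_{\sigma\in S_N}\operatorname{sgn}(\sigma)\,W(x,a_{\sigma(1)},\dots,a_{\sigma(N)})\cdot C\Big)\Big). \tag{9}$$

Put
$$\mathrm{St}=\sum_{\sigma\in S_N}\operatorname{sgn}(\sigma)\,a_{\sigma(1)}\cdots a_{\sigma(N)},\qquad P=\langle x\cdot \mathrm{St}\rangle .$$

**Lemma 8.** We have
$$\sum_{\sigma\in S_N}\operatorname{sgn}(\sigma)\,W(x,a_{\sigma(1)},\dots,a_{\sigma(N)})=-4\,\nu P .$$

*Proof.* Write W = W′ + W″, where W′ consists of the two terms of (8) with I or J empty.

Since N + 1 is odd, each term of W″ contains a nonempty cyclic word of even length. Rotating that word is an odd permutation of the letters that fixes the term. So the alternating sum of W″ over all permutations of its N + 1 letters is zero.

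By (8), W″ is invariant under cyclic rotation of ℓ₀, …, ℓ_N, and these rotations are even permutations. So that alternating sum is N + 1 times the alternating sum over the permutations fixing ℓ₀. Hence W″ contributes nothing.

The remaining part is
$$W'=-2\nu\big(\langle \ell_0\ell_1\cdots\ell_N\rangle+\langle\ell_0\ell_N\cdots\ell_1\rangle\big).$$
Reversing N letters is an even permutation because 4 divides N. So each of the two terms contributes −2νP. ∎

Define
$$M=\Delta_{a_1b_1}\cdots\Delta_{a_Nb_N}(PC)\in E(\{x,y,z\}).$$
By (2), (9) and Lemma 8, w(X_k) = ±4ε(νM). The element M is even, so it has the form
$$M=m_x\langle x\rangle\langle yz\rangle+m_y\langle y\rangle\langle zx\rangle+m_z\langle z\rangle\langle xy\rangle+\nu\,(\cdots). \tag{10}$$

By Lemma 8, νM is a linear combination of contracted products, so (5) applies to it. Erasing x gives (m_y − m_z)ν⟨y⟩⟨z⟩ = 0. Erasing y gives m_x = m_z in the same way. Hence
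$$w(X_k)=\pm12\,m_x. \tag{11}$$

The factor ν has now been split off. So we may compute m_x in a model in which ν = 0.

## 5. A computation with 2 × 2 matrices

Let 𝒪 be the free supercommutative ℂ-algebra with even generators a⁰_{ij} and odd generators a¹_{ij}, for each letter a and 1 ≤ i, j ≤ 2. Send the letter a to the matrix (a⁰_{ij} + a¹_{ij}), and send words to ordinary matrix products over the ring 𝒪.

For a matrix A, write A = A₀ + A₁ according to the parity of its entries, and set
$$\operatorname{ev}\langle A\rangle=\operatorname{tr}A_1 .$$
This is invariant under rotation of words, since tr(AB)₁ = tr(A₀B₁ + A₁B₀) = tr(BA)₁. Its values are odd, so it extends to an algebra map ev: E → 𝒪. Note that ev(ν) = 0.

Using left derivatives, define
$$D_{ab}=\sum_{i,j}\Big(\frac{\partial}{\partial a^1_{ij}}\frac{\partial}{\partial b^0_{ji}}-\frac{\partial}{\partial b^1_{ji}}\frac{\partial}{\partial a^0_{ij}}\Big).$$

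**Lemma 9.** For distinct a, b ∈ S, we have ev ∘ Δ_{ab} = D_{ab} ∘ ev on E(S).

*Proof.* The right-hand factor R in (1) plays no role. If A does not contain a, the derivatives of ev⟨aA⟩ with respect to a¹_{ij} and a⁰_{ij} are (A₀)_{ji} and (A₁)_{ji}. Hence
$$D_{ab}\operatorname{ev}\big(\langle aA\rangle\langle bB\rangle\big)=\operatorname{tr}(A_0B_1)+\operatorname{tr}(A_1B_0)=\operatorname{ev}\langle AB\rangle .$$
In the second term, the minus sign in D_{ab} cancels the sign from moving ∂/∂b¹_{ji} past (A₁)_{ji}.

On ev⟨aAbB⟩, the first half of D_{ab} gives the even part of tr A · tr B. The second half gives minus the even part of tr B · tr A. Their sum is 2 tr A₁ · tr B₁, as required. ∎

**Proposition 10.** m_x = ±2(N+1)!/3.

*Proof.* Let f₀ = I/√2, and let f₁, f₂, f₃ be the Pauli matrices divided by √2. These matrices are orthonormal for the trace form. In the corresponding coordinates,
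$$D_{ab}=\sum_{\alpha=0}^3\Big(\frac{\partial}{\partial a^1_\alpha}\frac{\partial}{\partial b^0_\alpha}-\frac{\partial}{\partial b^1_\alpha}\frac{\partial}{\partial a^0_\alpha}\Big).$$

Specialize the three legs to
$$x=\zeta I,\qquad y=\eta U,\qquad z=V,$$
where ζ, η are odd variables and U, V ∈ 𝔰𝔩₂(ℂ). By (10),
$$\operatorname{ev}M=2m_x\,\zeta\eta\operatorname{tr}(UV). \tag{12}$$

On the other hand, Lemma 9 gives ev M = D_{a₁b₁}⋯D_{a_N b_N}(ev P · ev C). Expand this product of operators. A term chooses, for each i, an index α_i and a parity for b_i. It then extracts the coefficient in which b_i is a multiple of f_{α_i} of that parity and a_i is a multiple of f_{α_i} of the opposite parity.

*Terms with some α_i = 0 vanish.* If b_i is an even scalar matrix, then ad_{b_i} = 0, so C vanishes. Otherwise a_i is an even scalar matrix. Then St vanishes, because the N positions of a central argument contribute with alternating signs and N is even.

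*Among the remaining terms, those with some b_i odd vanish.* All the b_i are now traceless. If exactly one is odd, then y·ad_{b₁}⋯ad_{b_N}(z) has even entries, so ev C = 0.

If at least two are odd, evaluate the nested commutator from the inside. Just before the second odd b_i is applied, we have an odd multiple of a traceless complex matrix. Applying that b_i gives an even multiple of the anticommutator of two traceless 2 × 2 matrices, which is a scalar matrix. This is killed by the next commutator, or by tr U = 0 if there is none.

*The surviving terms.* All b_i are even, all a_i are odd, and α = (α₁, …, α_N) lies in {1,2,3}^N. Substituting a_i = θ_i f_{α_i}, with θ_i odd, turns ev P into ζθ₁⋯θ_N t_α, where
$$t_\alpha=\sum_{\sigma\in S_N}\operatorname{tr}\big(f_{\alpha_{\sigma(1)}}\cdots f_{\alpha_{\sigma(N)}}\big).$$
The sign produced by the odd derivatives depends only on N. Thus
$$\operatorname{ev}M=\pm\,\zeta\eta\operatorname{tr}\big(U\,\Omega(V)\big),\qquad \Omega=\sum_\alpha t_\alpha\,\mathrm{ad}_{f_{\alpha_1}}\cdots\mathrm{ad}_{f_{\alpha_N}} . \tag{13}$$

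The tensor t_α is invariant under the adjoint action. By Schur's lemma, Ω acts on 𝔰𝔩₂(ℂ) by the scalar (tr Ω)/3.

For ξ = ξ₁f₁ + ξ₂f₂ + ξ₃f₃ with real coordinates, put t(ξ) = tr(ξ^N) and s(ξ) = tr((ad_ξ)^N). Then t_α = ∂_{α₁}⋯∂_{α_N}t, so tr Ω = s(∂)t.

The eigenvalues of ξ are ±|ξ|/√2, and those of ad_ξ are 0 and ±√2|ξ|. Hence
$$t(\xi)=2^{1-N/2}|\xi|^N,\qquad s(\xi)=2^{1+N/2}|\xi|^N .$$
In three variables, ∇²|ξ|^j = j(j+1)|ξ|^{j−2}. Therefore
$$\operatorname{tr}\Omega=4\,(\nabla^2)^{N/2}|\xi|^N=4\,(N+1)!\,.$$
Comparing (12) and (13) with tr(UV) ≠ 0 gives 2m_x = ±4(N+1)!/3. ∎

**Proof of Theorem 1.** By Proposition 7, w is a linear map on 𝒜_{4k+2}. By (11) and Proposition 10, w(X_k) = ±8(N+1)!. ∎

## 6. Proofs of the corollaries

**Corollary 2.** Apply Watanabe's theorem with d = 4 and m = 4k + 1. The second assertion follows from the standard homotopy equivalence Diff(S⁴) ≃ O(5) × Diff(D⁴, ∂). ∎

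**Corollary 3.** Combine Theorem 1 for k = 3 with the computed bound dim 𝒜₁₄ ≤ 1 of [Wi]. ∎

**Corollary 4.** Chan, Galatius and Payne [CGP] identify Gr^W_{6g−6}H^{4g−6−j}(ℳ_g; ℚ) with the degree-j homology of the g-loop even graph chain complex, in which a graph with e edges has degree e − 2g. For j = g − 3, this homology is dual to 𝒜_g. ∎

**Remark.** The weight system w vanishes unless g ≡ 2 (mod 4), which is consistent with the zeros in the table of §1. To see this, let ρ be the automorphism of E ⊗ ℂ that reverses each cyclic word and multiplies its generator by i. From the definitions, ρY = −iY, ρΔ_{ab} = −iΔ_{ab}ρ and ερ = −iε. Formula (6) involves 2g − 3 vertices and 3g − 6 contractions, so w = (−i)^{5g−10}w. In particular, w does not decide the case g = 13 of Willwacher's conjecture.
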